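\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\Var}{Var}

\title[Langevin equations from Newtonian gases]{Derivation of Langevin equations from Newtonian Coulomb and Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the Langevin equation from Newton's laws for a particle in a one-dimensional gas with pair potential $1/x$, at fixed density and temperature. For the potential $x^{-\al}$ with $0<\al<1$ the limit is a fractional Langevin equation. In both cases we prove the Einstein relation for a constant force of any size.
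\end{abstract}
\maketitle

\section{Introduction}
Newton's equations for the one-dimensional Riesz gas\footnote{For $\al=1$ these are ordinary Coulomb charges confined to a wire.} read
\be\label{newton}
M_j\ddot x_j=\al\sum_{m\ge1}\left[\frac1{(x_j-x_{j-m})^{\al+1}}-\frac1{(x_{j+m}-x_j)^{\al+1}}\right]+f_j .
\ee
We take $0<\al\le1$ and put $N$ ordered particles on a circle of length $N$, so that $x_{j+N}=x_j+N$. Particle $0$ is \emph{tagged}. It has mass $M_0=M\ge1$ and feels an external force $f_0$. The others have $M_j=1$ and $f_j=0$. The interaction energy is
\be\label{energy}
\V:=\sum_{j\in\Z_N}\sum_{m\ge1}m^{-\al}\,w\Big(\frac{x_{j+m}-x_j}m\Big),\qquad w(s):=s^{-\al}-1+\al(s-1).
\ee
Fix $\beta>0$. At time zero the gaps $r_j:=x_{j+1}-x_j$ have the \emph{Gibbs law}, with density proportional to $e^{-\beta\V}$ on $\{r_j>0,\ \sum r_j=N\}$. The velocities $\dot x_j(0)$, $j\neq0$, are centered Gaussians of variance $1/\beta$. The gap vector, these velocities and the pair $(x_0(0),\dot x_0(0))$ are independent. There is no other randomness.

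It is an old problem to show that a particle in a mechanical fluid performs Brownian motion, and that a heavy one obeys the Langevin equation; see \cite[Part I, Chapter 8]{Spo}. The known results at fixed density and coupling concern solvable media. Harris \cite{Ha} and Spitzer \cite{Spi} treat hard points of equal mass. Holley \cite{Ho} and D\"urr, Goldstein \& Lebowitz \cite{DGL} treat a heavy particle in an ideal gas. Ford, Kac \& Mazur \cite{FKM} and Kupferman \cite{K} use harmonic baths. Most recently, Aggarwal \& Nicoletti \cite{AN} obtained Brownian motion in the integrable Toda lattice. Other derivations pass to a limit of low density \cite{BGS} or weak coupling \cite{BLB}. For a gas with no integrable structure, at fixed density and temperature, there are simulations \cite{RDNS}, but we know of no theorem.

We solve this problem for \eqref{newton}. To state the scaling, let
\[
c_m:=\al(\al+1)m^{-\al-2},\qquad \omega(k)^2:=2\sum_{m\ge1}c_m(1-\cos km).
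\]
Comparison with an integral shows that, as $k\to0$,
\be\label{disp}
\omega(k)^2\sim\begin{cases}\kappa|k|^{1+\al},&\al<1,\\ 2k^2\log(1/|k|),&\al=1,\end{cases}
\qquad \kappa:=\frac{\pi}{\Gamma(\al)\cos(\pi\al/2)}.
\ee
Given a large length $L$, put
\[
T:=\frac1{\omega(1/L)},\quad \sigma:=\frac T{\sqrt L},\quad H:=\frac\al{1+\al},\quad \gamma:=(1+\al)\sin\frac\pi{1+\al}.
\]
Here $T$ is the unit of time and $\sigma$ the unit of displacement. Note that $1\ll\sigma^2\ll L$ and that every large time is a value of $T$. \emph{All limits are taken as $L\to\infty$ and $N/L\to\infty$.} We write
\[
\J^aY(\tau):=\frac1{\Gamma(a)}\int_0^\tau(\tau-s)^{a-1}Y(s)\,ds,\qquad \J^0Y:=Y.
\]

\begin{theorem}\label{main}
Let $F:\R\to\R$ be Lipschitz, let $f_0=\sigma^{-1}F(x_0/\sigma)$, and suppose $M/L\to\mu\in[0,\infty)$. Assume that $(X_0,V_0):=(x_0(0)/\sigma,\sqrt M\dot x_0(0))$ has a density which does not depend on $L$. Then
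\[
X_L(\tau):=\sigma^{-1}x_0(T\tau)\quad\text{and}\quad P_L(\tau):=L^{-1/2}M\dot x_0(T\tau)
\]
converge in law in $C([0,\infty);\R^2)$ to the unique continuous solution of
\be\label{langevin}
\begin{gathered}
\mu(X-X_0)=\J^1P,\\
P-\sqrt\mu\,V_0+\gamma\J^{1-2H}(X-X_0)=\J^1F(X)+\Xi .
\end{gathered}
\ee
The noise $\Xi$ is a fractional Brownian motion, independent of $(X_0,V_0)$, with
\[
\E\,\Xi(\tau)^2=\frac{2\gamma\,\tau^{2-2H}}{\beta\,\Gamma(3-2H)}.
\]
\end{theorem}

For $\al=1$ we have $H=1/2$ and $\gamma=2$, and \eqref{langevin} is the classical Langevin equation
\[
\mu\,dX=P\,d\tau,\qquad dP=F(X)\,d\tau-\gamma\,dX+\sqrt{2\gamma/\beta}\,dB .
\]
Our second result concerns a particle identical to the others. Put
\[
\chi(t):=\frac{\kappa^{-1/(1+\al)}\,t^{2H}}{\gamma\,\Gamma(1+2H)}\quad(\al<1),\qquad \chi(t):=\frac t{2\sqrt{2\log t}}\quad(\al=1),
\]
so that $\chi(T)\sim\sigma^2/(\gamma\Gamma(1+2H))$.

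\begin{theorem}\label{einstein}
Let $M=1$ and $x_0(0)=0$, and let $\dot x_0(0)$ be a centered Gaussian of variance $1/\beta$.
\begin{enumerate}
\item[(i)] If $f_0=0$, then $x_0(T\,\cdot)/\sqrt{2\chi(T)/\beta}$ converges in law to a standard fractional Brownian motion of index $H$, and $\E x_0(T)^2\sim2\chi(T)/\beta$.
\item[(ii)] If $f_0=f$ is any fixed real number, then $x_0(T)/\chi(T)\to f$ in probability.
\end{enumerate}
\end{theorem}

\begin{remark}
Together, (i) and (ii) are the Einstein relation. Part (ii) does not follow from Theorem \ref{main}, since the force is not scaled down and the work it does diverges. For bounded interactions, Butt\`a, Caglioti \& Marchioro \cite{BCM} proved that a driven particle accelerates forever, and they argued that a linear law requires an unbounded interaction. Here the response is exactly linear in $f$.
\end{remark}

\begin{remark}
By homogeneity, any density and any charge can be absorbed into $\beta$. Since $N$ may grow arbitrarily fast, both theorems also hold for any subsequential limits of the tagged path obtained by first sending $N\to\infty$. We do not construct the infinite flow, and we prove nothing for $\al>1$. When $\al=1$ the limit in (i) is ordinary Brownian motion, but its normalization carries a logarithm.
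\end{remark}

\begin{remark}
Rigidity and a central limit theorem for the Gibbs law with $\al<1$ are due to Boursier \cite{Bou}. For the overdamped gas, in which every particle is driven by its own noise, a fractional Brownian limit of index $H/2$ is predicted in \cite{DKM,TLS}.
\end{remark}

\begin{remark}
We borrow several devices. Convexity and integration by parts are used for this Gibbs law in \cite{Bou}. Pei \cite{P} combines the Brascamp--Lieb inequality with a deterministic electrical flow for negative exponents, and \eqref{upper} is a bound of that kind. The renormalized energy \eqref{energy} and the relative energy of Section \ref{relative} are the functionals used by Wright \cite{W} for small long waves when $\al>1$.
\end{remark}

Section \ref{residual} shows that the nonlinear part of the force is negligible at long wavelengths in equilibrium. Section \ref{relative} compares an arbitrary state with equilibrium. Sections \ref{proof1} and \ref{proof2} contain the proofs of the two theorems.

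\section{Residual estimates in equilibrium}\label{residual}
Let $u_j:=x_j-j$, a vector in $\R^{\Z_N}$. A \emph{bond} is a pair $I=(j,m)$ with $j\in\Z_N$ and $m\ge1$. The letter $m$ always denotes the length of $I$. Put
\[
\nabla_I\phi:=\phi_{j+m}-\phi_j,\quad d_I:=x_{j+m}-x_j,\quad \rho_I:=d_I/m,\quad e_I:=m^{-\al}w(\rho_I).
\]
We write $\nabla\phi$ for $(\phi_{j+1}-\phi_j)_j$, $|\cdot|$ and $|\cdot|_\infty$ for the Euclidean and maximum norms, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Constants never depend on $N$ or $L$.

The Hessian of $\V=\sum_Ie_I$ with respect to $u$ is given by
\be\label{hess}
\ip\phi{\V''\phi}=\sum_Ic_m\rho_I^{-\al-2}(\nabla_I\phi)^2 .
\ee
Let $A$ be its value at $u=0$. This is the Fourier multiplier with symbol $\omega(k)^2$, where $k\in(2\pi/N)\Z\cap(-\pi,\pi]$. Then \eqref{newton} becomes
\be\label{split}
M_j\ddot u_j+(Au)_j=R_j+f_j,\qquad R:=Au-\V'(u).
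\ee
The \emph{residual} $R$ depends only on the gaps. It is not small at any single site. However, at wave number $k$ it has size at most $|k|$, while $Au$ has size $\omega(k)\gg|k|$.

\begin{proposition}\label{res}
Under the Gibbs law, for all $\phi\in\R^{\Z_N}$ and $1\le p<\infty$,
\begin{gather}
\|\ip\phi R\|_2\le C|\nabla\phi|,\label{R}\\
\|\ip{A\phi}u\|_p+\|\ip\phi{\V'}\|_4\le C_p\ip\phi{A\phi}^{1/2}.\label{lin}
\end{gather}
\end{proposition}

\begin{proof}
The Gibbs law is log-concave by \eqref{hess}. We use three standard facts about such laws. Their marginals are log-concave \cite{BrL}. Every affine function $\Phi$ satisfies $\|\Phi\|_p\le C_p\|\Phi\|_1$ (Borell's lemma \cite{Bor}). Finally, the Brascamp--Lieb inequality \cite{BrL} says that if $|\partial_\phi\Phi|^2\le Q\ip\phi{\V''\phi}$ for all directions $\phi$, then $\beta\Var\Phi\le\E Q$. Keeping only $m=1$ in \eqref{hess} gives the special case
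\be\label{poincare}
\Var\Phi\le C\,\E\sum_ir_i^{\al+2}(\partial\Phi/\partial r_i)^2 .
\ee

{\bf Part 1: moments of the gaps.} We claim that
\be\label{moments}
\|\rho_I\|_p+\|\rho_I^{-1}\|_p\le C_p,\qquad\|\rho_I-1\|_p\le C_pm^{-1/2}.
\ee
Cyclic symmetry gives $\E r_0=1$, so Borell's lemma bounds the positive moments of $r_0$.

Since $\V-r_0^{-\al}$ is still convex, the density of $r_0$ has the form $\pi(r)=\exp(-\beta r^{-\al}-U(r))$ with $U$ convex. Let $C_0:=\beta\al2^{\al+1}+3$. Suppose the right derivative $U'(1/2)$ exceeded $C_0$. Then $\pi(r)e^{3r}$ would decrease for $r\ge1/2$, forcing $\E r_0\le1/2+1/3$, which is false. Hence $U'\le C_0$ on $(0,1/2)$, and
\[
\pi(r)\le Ce^{-\beta r^{-\al}}\pi(r')\quad\text{for } r\le1/4\le r'\le1/2 .
\]
Averaging over $r'$ bounds all negative moments of $r_0$. Jensen's inequality now gives the first half of \eqref{moments}.

For $m\le N$, \eqref{poincare} gives $\Var d_I\le Cm$, and periodicity extends this to all $m$. Borell's lemma gives the second half.

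{\bf Part 2: three second moments.} Let $\Phi:=\ip{A\phi}u=\sum_Ic_m\nabla_I\phi\,\nabla_Iu$, which has mean zero. By Cauchy--Schwarz and \eqref{hess}, we may take $Q=\sum_Ic_m\rho_I^{\al+2}(\nabla_I\phi)^2$ in the Brascamp--Lieb inequality. Thus
\be\label{upper}
\beta\,\E\Phi^2\le\sum_Ic_m\,\E\rho_I^{\al+2}\,(\nabla_I\phi)^2 .
\ee
Let $D:=\ip\phi{\V'}$. The Gibbs density vanishes to infinite order at the boundary. So for smooth $\Theta$ with at most power singularities there,
\be\label{ibp}
\beta\,\E[D\Theta]=\E\,\partial_\phi\Theta .
\ee
The choices $\Theta=\Phi$ and $\Theta=D$ give
\[
\beta\,\E[D\Phi]=\sum_Ic_m(\nabla_I\phi)^2,\qquad \beta\,\E D^2=\sum_Ic_m\,\E\rho_I^{-\al-2}\,(\nabla_I\phi)^2 .
\]

{\bf Part 3: the cancellation.} We have $\ip\phi R=\Phi-D$ and $\sum_j(\phi_{j+m}-\phi_j)^2\le m^2|\nabla\phi|^2$. Therefore Part 2 and \eqref{moments} yield
\[
\beta\,\E\ip\phi R^2\le\sum_Ic_m\,\E\big(\rho_I^{1+\al/2}-\rho_I^{-1-\al/2}\big)^2(\nabla_I\phi)^2\le C\sum_{m\ge1}m^{-\al-1}|\nabla\phi|^2 .
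\]
This is \eqref{R}. The bound on $\Phi$ in \eqref{lin} follows from \eqref{upper} and Borell's lemma. Taking $\Theta=D^3$ in \eqref{ibp} gives $\beta\|D\|_4^2\le3\|\ip\phi{\V''\phi}\|_2\le C\ip\phi{A\phi}$.
\end{proof}

We also need some facts about $A$. For $0<|k|\le\pi$,
\be\label{omega}
\omega(k)^2\asymp\sum_mc_m\min(1,k^2m^2)\asymp\begin{cases}|k|^{1+\al},&\al<1,\\ k^2\log(4/|k|),&\al=1.\end{cases}
\ee
By \eqref{disp}, $T^2\omega(\xi/L)^2\to|\xi|^{1+\al}$ locally uniformly. By \eqref{omega},
\be\label{potter}
c|\xi|^{1+\al/2}\one_{|\xi|\ge1}\le T^2\omega(\xi/L)^2\le C(1+\xi^2)\quad\text{for }|\xi|\le\pi L .
\ee
Taking $A\phi=\delta_{j+m}-\delta_j$ in \eqref{lin} gives
\be\label{rigid}
\E(\nabla_Iu)^2\le\frac CN\sum_{k\ne0}\frac{\min(1,k^2m^2)}{|k|^{1+\al}}\le Cm^\al .
\ee

For $\la>0$ we always write $z:=\la/T$ and $|\psi|_*^2:=z^2|\psi|^2+\ip\psi{A\psi}$. Define
\[
\phi^\la:=(z^2+A)^{-1}\delta_0,\qquad G_L(\la):=\sigma^{-2}\phi^\la_0=\sigma^{-2}|\phi^\la|_*^2 .
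\]

\begin{lemma}\label{green}
For fixed $\la$ we have $G_L(\la)\to G(\la):=\la^{-2H}/\gamma$ and $|\nabla\phi^\la|=o(\sigma)$. Moreover $G_L(\la)\le C\la^{-2\al/(2+\al)}$ for all $\la\ge1$.
\end{lemma}

\begin{proof}
The expression
\[
G_L(\la)=\frac LN\sum_k\frac1{\la^2+T^2\omega(k)^2}
\]
is a Riemann sum in $\xi=Lk$ with mesh $2\pi L/N$. So \eqref{potter} gives the upper bound, and also the convergence to $\frac1{2\pi}\int_\R(\la^2+|\xi|^{1+\al})^{-1}d\xi=G(\la)$. By \eqref{omega}, for every $\ep>0$ we have $k^2\le\ep\,\omega^2+C_\ep\omega^4$. Hence $|\nabla\phi^\la|^2\le\ep\sigma^2G_L(\la)+C_\ep$.
\end{proof}

\section{A general relative energy estimate}\label{relative}
This section is needed only for Theorem \ref{einstein}(ii). All masses equal one, and $v=\dot u$. The equilibrium law of the gaps and velocities has density proportional to $e^{-\beta\mathcal E}$, where $\mathcal E:=|v|^2/2+\V$.

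\begin{proposition}\label{couple}
Suppose the law of $(r,v)$ has relative entropy $\beta h<\infty$ with respect to equilibrium. Then it can be coupled to an equilibrium state $(\bar r,\bar v)$ so that the following hold.
\begin{enumerate}
\item[(a)] $\E|v-\bar v|^2\le2h$.
\item[(b)] For deterministic $a_I\ge0$,
\[
\E\sum_Ic_ma_I|d_I-\bar d_I|\le C\Big(h\sum_Ic_ma_I^2\Big)^{1/2}+Ch\sup_I\frac{a_I}m .
\]
\item[(c)] If a deterministic set $\I$ has at most $n$ bonds of each length, then $\E\sum_{I\in\I}|e_I-\bar e_I|\le C(\sqrt{nh}+h)$.
\item[(d)] For $\ep>0$ and $m\le N$, we have $\E d_I\le\ep h+C_\ep m$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Part 1: the coupling.} We use the following transport inequality \cite{BoL}, \cite[Proposition 1]{CE}. Let $U$ be a convex $C^1$ function on a Euclidean space with $\int e^{-U}=1$, and let $\nu$ be any law. Then there are $\bar y$ with density $e^{-U}$ and $y$ with law $\nu$ for which $\E[U(y)-U(\bar y)-U'(\bar y)(y-\bar y)]$ is at most the entropy of $\nu$ relative to $e^{-U}$.

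Our $\mathcal E$ is finite only on an open convex set. So we apply the inequality to its Moreau--Yosida regularizations, which increase to $\mathcal E$. The entropies have upper limit at most $\beta h$. The couplings are tight, and the costs are nonnegative and converge locally uniformly on that set. By Fatou's lemma a limiting coupling satisfies
\[
\E\Big[\frac12|v-\bar v|^2+W\Big]\le h,\qquad W:=\sum_IW_I,\quad W_I:=\bar d_I^{-\al}w(d_I/\bar d_I).
\]
This proves (a). Since $w(s)\ge c(s-1)^2/(s+1)$,
\be\label{W}
W_I\ge c\,\bar d_I^{-\al-1}\frac{(d_I-\bar d_I)^2}{d_I+\bar d_I}.
\ee

{\bf Part 2: large gaps.} Write $i\in I$ if $j\le i<j+m$, with indices lifted to $\Z$. Counting multiplicity, each gap lies in $m$ bonds of length $m$. Let $Z_i\ge1$ be the least integer such that $\bar d_I\le2m$ whenever $i\in I$ and $m\ge Z_i$. Then $\bar r_i\le2Z_i$. By \eqref{moments}, the probability that $Z_i>n$ is at most $C_p\sum_{m\ge n}m^{1-p/2}$. So every moment of $Z_i$ is bounded.

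If $\bar d_I\le2m$, then \eqref{W} gives
\[
W_I\ge cm^{-\al-1}(d_I-4m)_+\ge cm^{-\al-1}\sum_{i\in I}(r_i-4m)_+ .
\]
Hence $W\ge c\sum_i\sum_{m\ge Z_i}m^{-\al}(r_i-4m)_+$. Given an integer $K\ge3$, we keep the terms with $m\le KZ_i^2$ and use $m^{-\al}\ge Z_i^{1-\al}/m$. The result is
\be\label{large}
\sum_ir_i\,\one\{r_i>8KZ_i^2\}\,Z_i^{1-\al}\log(KZ_i)\le CW,
\ee
with $C$ independent of $K$. In particular $d_I\le8K\sum_{i\in I}Z_i^2+CW/\log K$ for $m\le N$. This proves (d).

{\bf Part 3: a bound for each bond.} Put $S_I:=48\sum_{i\in I}Z_i^2$, so that $S_I\ge\bar d_I$ and $\|S_I\|_p\le C_pm$. We claim that there are $b_I\ge0$ with
\be\label{bond}
|d_I-\bar d_I|\le CS_I^{1+\al/2}W_I^{1/2}+\min(m,\bar d_I)^{1+\al}b_I,\qquad\sum_Ib_I\le CW .
\ee
If $d_I\le S_I$, then \eqref{W} allows $b_I=0$. If $\bar d_I\le2m$, then \eqref{W} gives
\[
|d_I-\bar d_I|\le C\bar d_I^{1+\al/2}W_I^{1/2}+C\bar d_I^{1+\al}W_I,
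\]
which allows $b_I=CW_I$. In the remaining case $d_I>S_I$, so
\[
|d_I-\bar d_I|\le d_I\le2\sum_{i\in I}r_i\one\{r_i>24Z_i^2\}=:m^{1+\al}b_I .
\]
Also $\bar d_I>2m$, so $m<Z_i$ for every $i\in I$. Since $\sum_{m<Z}m^{-\al}\le Z^{1-\al}\log(3Z)$, these $b_I$ sum to at most $CW$ by \eqref{large} with $K=3$. The claim follows.

Now (b) follows from \eqref{bond} and Cauchy--Schwarz. For (c), write
\[
e_I-\bar e_I=W_I+\al\big(m^{-\al-1}-\bar d_I^{-\al-1}\big)(d_I-\bar d_I).
\]
The first factor in parentheses has modulus at most $\min(m,\bar d_I)^{-\al-1}$. By \eqref{moments}, its product with $S_I^{1+\al/2}$ has second moment at most $Cm^{-\al-1}$, and this sums over $\I$ to at most $Cn$. So \eqref{bond} and Cauchy--Schwarz give (c).
\end{proof}

Combining (a) and (b) with \eqref{lin}, we get for every deterministic $\psi$
\be\label{noneq}
\begin{split}
\E|\ip\psi v|&\le C|\psi|\sqrt{1+h},\\
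\E|\ip{A\psi}u|&\le C\ip\psi{A\psi}^{1/2}\sqrt{1+h}+Ch|\nabla\psi|_\infty .
\end{split}
\ee

\section{Proof of Theorem \ref{main}}\label{proof1}
Solutions of \eqref{newton} are global. Indeed, Gr\"onwall's inequality bounds the energy on finite time intervals, and bounded energy keeps the gaps away from zero.

The limit equation is also well posed. For $\mu>0$, \eqref{langevin} is a Volterra system with locally integrable kernels and a Lipschitz nonlinearity. For $\mu=0$ it forces $P=0$. The path $\Xi$ vanishes at $0$ and is locally H\"older of an order greater than $1-2H$, so $\Xi=\gamma\J^{1-2H}B$ for a continuous $B$. Then \eqref{langevin} is equivalent to $X=X_0+B+\gamma^{-1}\J^{2H}F(X)$. In both cases Picard iteration gives a unique global solution.

\begin{proof}[Proof of Theorem \ref{main} and of Theorem \ref{einstein}(i)]
Until Part 4 we assume that $V_0$ is a centered Gaussian of variance $1/\beta$, independent of $X_0$. We also assume one of two things. Either $F=0$, in which case $X_0$ may be constant, or $F=-U'$ is bounded and $X_0$ has density proportional to $e^{-\beta U}$. By Liouville's theorem, the gaps then have the Gibbs law at every time, and the velocities are independent centered Gaussians of variances $1/(\beta M_j)$.

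{\bf Part 1: tightness.} For $0<s\le1/2$ take $\la=1/s$ and write
\[
x_0=z^2\ip{\phi^\la}u+\ip{A\phi^\la}u .
\]
Over a time $sT=1/z$ the first term changes by at most $C_pz|\phi^\la|$ in $L^p$. The second term is controlled by \eqref{lin}. So Lemma \ref{green} gives
\be\label{holder}
\|X_L(\tau+s)-X_L(\tau)\|_p\le C_pG_L(1/s)^{1/2}\le C_ps^{\al/(2+\al)} .
\ee

For the momentum let $\ell:=\lceil sL\rceil$ and $\eta_j:=(1-|j|/\ell)_+$. Then $\sum_{j\ne0}\eta_j^2\le2sL$. By \eqref{omega} and \eqref{potter},
\[
\ip\eta{A\eta}\le C\ell\,\omega(1/\ell)^2\le CL^2/(\ell T^2).
\]
Integrating $\frac d{dt}\sum_jM_j\eta_j\dot u_j=-\ip\eta{\V'}+f_0$ and using \eqref{lin}, we find
\[
\|P_L(\tau+s)-P_L(\tau)\|_4\le C\big(\sqrt s+s\sqrt{L/\ell}+s\big)\le C\sqrt s .
\]
By Kolmogorov's criterion $(X_L,P_L)$ is tight.

{\bf Part 2: an exact identity.} A tilde denotes the Laplace transform in $\tau$, evaluated at $\la$. Let $Y_L:=X_L-X_0$. Pair \eqref{split} with $e^{-zt}\phi^\la/(\sigma T)$, integrate by parts in $t$, and use $(z^2+A)\phi^\la=\delta_0$. This gives
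\begin{multline}\label{laplace}
\Big(1-\frac{\la^2G_L}L\Big)\widetilde Y_L+G_L\Big(\la\widetilde P_L-P_L(0)-\widetilde{F(X_L)}\Big)\\
=\zeta_L(\la)+\frac1{\sigma T}\int_0^\infty e^{-zt}\ip{\phi^\la}{R(t)}\,dt,
\end{multline}
where
\[
\zeta_L(\la):=\frac1{\sigma T}\sum_{j\ne0}\phi^\la_j\dot u_j(0)-\frac1{\sigma\la}\ip{A\phi^\la}{u(0)} .
\]
By stationarity and \eqref{R}, the last term of \eqref{laplace} has $L^2$ norm at most $C|\nabla\phi^\la|/(\la\sigma)$. This tends to zero by Lemma \ref{green}.

{\bf Part 3: the noise.} The family $\zeta_L$ is independent of $(X_0,V_0)$. A finite linear combination of its values is the sum of a Gaussian variable and an independent variable $\Phi=\ip{A\psi}{u(0)}$. By Lemma \ref{green}, $\ip\psi{A\psi}$ is bounded and $|\nabla\psi|\to0$. By \eqref{R} and \eqref{ibp}, uniformly in $s$,
\[
\frac d{ds}\E e^{is\Phi}=i\,\E\big[\ip\psi{\V'}e^{is\Phi}\big]+o(1)=-\frac s\beta\ip\psi{A\psi}\,\E e^{is\Phi}+o(1).
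\]
So $\Phi$ is asymptotically Gaussian with variance $\ip\psi{A\psi}/\beta$.

With $z'=\la'/T$, partial fractions give
\[
zz'\ip{\phi^\la}{\phi^{\la'}}+\ip{\phi^\la}{A\phi^{\la'}}=\frac{z\phi_0^\la+z'\phi_0^{\la'}}{z+z'} .
\]
The missing term $j=0$ in $\zeta_L$ changes covariances by $O(1/L)$. Hence the finite-dimensional laws of $\zeta_L$ converge to those of a centered Gaussian family $\zeta$ with covariance
\[
\frac{\la^{1-2H}+\la'^{\,1-2H}}{\beta\gamma\,\la\la'(\la+\la')} .
\]
The Laplace transform of a standard fractional Brownian motion of index $K$ has covariance
\[
\Gamma(1+2K)\,\frac{\la^{1-2K}+\la'^{\,1-2K}}{2\la\la'(\la+\la')} .
\]
Taking $K=H$ shows that $\zeta$ is the transform of a fractional Brownian motion with variance $2\tau^{2H}/(\beta\gamma\Gamma(1+2H))$. Taking $K=1-H$ shows that $\gamma\la^{2H-1}\zeta(\la)$ is the transform of the noise in Theorem \ref{main}.

Let $(X,P,V_0)$ be a subsequential limit. The first equation of \eqref{langevin} holds because $(M/L)Y_L=\J^1P_L$. Use the second equation to define $\Xi$. The norms $\|Y_L(\tau)\|_2$ and $\|P_L(\tau)\|_2$ are at most $C(1+\tau)$, so we may pass to the limit in \eqref{laplace}. We find that $\la G(\la)\widetilde\Xi$ has the law of $\zeta$ and is independent of $(X_0,V_0)$. A continuous path is determined by its Laplace transform at rational $\la>0$, so $\Xi$ has the stated law. Uniqueness for \eqref{langevin} gives convergence along the full sequence.

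When $M=1$ and $F=0$, the limit of \eqref{laplace} says that the transform of $X-X_0$ has the law of $\zeta$. Together with the moment bound \eqref{holder}, this proves Theorem \ref{einstein}(i).

{\bf Part 4: general data and forces.} Keep $F=-U'$ bounded, with $e^{-\beta U}$ integrable. Any other density for $(X_0,V_0)$ arises from the one above through an integrable weight which does not depend on $L$. Approximating that weight in $L^1$ by bounded continuous functions extends the convergence to all densities.

For general $F$, choose a bounded Lipschitz function which equals $F$ on $[-a,a]$ and equals $-\operatorname{sgn}x$ for large $|x|$. This replacement does not alter the solution of \eqref{newton} until $|X_L|$ reaches $a$, nor that of \eqref{langevin} until $|X|$ does. The solution of \eqref{langevin} is global, so letting $a\to\infty$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{einstein}}\label{proof2}
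Only (ii) remains. The state is no longer stationary, and we compare it with equilibrium by means of Proposition \ref{couple}. Constants may now depend on $f$. Put $y_L(\tau):=\sigma^{-2}x_0(T\tau)$.

\begin{proof}[Proof of Theorem \ref{einstein}(ii)]
{\bf Part 1: the work.} The flow of $(r,v)$ preserves volume, and $\mathcal E(t)-\mathcal E(0)=fx_0(t)$. So the law at time $t$ has relative entropy $\beta h(t)$, where
\[
h(t)=f\,\E x_0(t).
\]
This is locally bounded in $t$, because $\sqrt{\mathcal E(t)}\le\sqrt{\mathcal E(0)}+|f|t$.

Let $n:=\lceil\sigma^2/\log L\rceil$ and $\theta_j:=n^{-1}(1-|j|/n)_+$. For fixed $\la$ put $g:=(z^2+A)^{-1}\theta$. The Fourier transform of $\theta$ satisfies $0\le\hat\theta(k)\le\min(1,C(nk)^{-2})$. Consequently
\be\label{g}
|g|_*^2\le\sigma^2G_L(\la),\qquad|\nabla g|_\infty\le\frac1N\sum_k\frac{|k|\hat\theta(k)}{z^2+\omega(k)^2}\to0 .
\ee
Indeed, for $\al<1$ the last sum is $O(n^{\al-1})$. For $\al=1$ the ranges $|k|\le1/L$, $1/L<|k|\le1/n$ and $|k|>1/n$ contribute $O(\sigma^2/L)$, $O(\log(L/n)/\log n)$ and $O(1/\log n)$, and $L/n\asymp\log^2L$.

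Now write
\[
u_0=\big(u_0-\ip\theta u\big)+z^2\ip gu+\ip{Ag}u .
\]
The particles are ordered, so the first term has modulus at most $x_n-x_{-n}$. By Proposition \ref{couple}(d),
\be\label{smooth}
\E|u_0-\ip\theta u|\le o(1)(h+\sigma^2).
\ee
Apply \eqref{noneq} to the third term and to the time derivative of the second. The same argument works with $\theta$ centered at any $j$. For $0\le t\le t'\le t+T/\la$ and $h_*:=1+\sup_{[0,t']}h$, we obtain
\be\label{increment}
\E|x_j(t')-x_j(t)|\le C\sigma\sqrt{G_L(\la)h_*}+o(1)(h_*+\sigma^2).
\ee
Here $C$ does not depend on $\la$, and $o(1)$ is uniform in $j$, $t$ and $t'$.

Take $j=0$ and $\la=1$. The numbers $h_i:=1+\sigma^{-2}\sup_{[0,iT]}h$ satisfy
\[
h_{i+1}\le h_i+C\sqrt{h_{i+1}}+o(1)h_{i+1}.
\]
We apply Young's inequality, iterate, and use \eqref{increment} again. For every $\ep>0$ and all large $L$ this yields
\be\label{apriori}
\sigma^{-2}h(T\tau)+\E|y_L(\tau)|\le C_\ep e^{\ep\tau}\quad\text{for all }\tau\ge0 .
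\ee
Taking $\la$ large in \eqref{increment} then gives
\be\label{equi}
\lim_{s\to0}\ \limsup_{L\to\infty}\ \sup_{|\tau-1|\le s}\E|y_L(\tau)-y_L(1)|=0 .
\ee

{\bf Part 2: the momentum balance.} For fixed $\la$ define
\[
\LL(\psi):=\frac1T\int_0^\infty e^{-zt}\big(z\ip\psi v+\ip{A\psi}u\big)\,dt .
\]

\begin{lemma}\label{balance}
Let $\varphi\in C_c^\infty(\R)$ and put $\psi_j:=\varphi(j/L)$ for $|j|\le N/2$. Then $\LL(\psi)\to f\varphi(0)/\la$ in probability.
\end{lemma}

\begin{proof}
We have $\LL(\psi)=\la\int_0^\infty e^{-\la\tau}Q(\tau)\,d\tau$, where
\[
Q(\tau):=\frac1T\Big[\ip\psi{v(T\tau)}+\int_0^{T\tau}\ip{A\psi}u\,dt\Big].
\]
Since $|\psi|^2\le CL$, $\ip\psi{A\psi}\le C\sigma^{-2}$ and $|\nabla\psi|_\infty\le C/L$, the bounds \eqref{noneq} and \eqref{apriori} give $\E|Q(\tau)|\le C_\ep e^{\ep\tau}$. Fix $\tau_0$ and a small $\delta>0$, and let
\[
\mathcal A:=\big\{|u_j(t)|\le\delta(L+|j|)\text{ for all }j\in\Z,\ t\le\tau_0T\big\}.
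\]
It suffices to show that the probability of $\mathcal A$ tends to one and that
\be\label{goal}
\sup_{\tau\le\tau_0}\E\big[\one_{\mathcal A}|Q(\tau)-f\varphi(0)\tau|\big]\le C\sqrt\delta+o(1).
\ee
From here on $t\le\tau_0T$, so $h\le C\sigma^2=o(L)$. The constant $C$ may depend on $\varphi$ and $\tau_0$ but not on $\delta$.

{\it Part 2a: the event $\mathcal A$.} Cut the labels $-N/2<j\le N/2$ into consecutive blocks, the one containing $j$ having length $b\asymp\delta'(L+|j|)$. Consider the average of $u$ over such a block. Its initial first moment is at most $C_{\delta'}b^{1/2}$, by \eqref{rigid}. Its time derivative has first moment at most $C\sigma b^{-1/2}$, by \eqref{noneq}. So the probability that its modulus ever exceeds $b$ is at most $C_{\delta'}(b^{-1/2}+T\sigma b^{-3/2})$.

Each dyadic range of $L+|j|$ holds $O(1/\delta')$ blocks. The sum over all blocks is therefore at most $C_{\delta'}(L^{-1/2}+\sigma^2/L)\to0$. Every particle lies between the mean positions of the two blocks adjacent to its own. If $\delta'$ is a small multiple of $\delta$, it follows that the probability of $\mathcal A$ tends to one.

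{\it Part 2b: testing at the actual positions.} Close encounters produce forces which the energy does not control. We avoid them by evaluating the test function at $x_j$ instead of $j$. Let $\Psi$ be the $N$-periodic extension of $\varphi(\cdot/L)$, and put
\[
q_I:=\frac{\Psi(x_{j+m})-\Psi(x_j)}{d_I},\qquad q_I^0:=\frac{\nabla_I\psi}m .
\]
The identity $sw'(s)=\al(\al+1)(s-1)-\al w(s)$ says that $d_I\,\partial e_I/\partial d_I=mc_m\nabla_Iu-\al e_I$. Therefore
\be\label{virial}
\frac d{dt}\sum_j\Psi(x_j)v_j+\ip{A\psi}u-f\varphi(0)=D_1+D_2,
\ee
where
\begin{align*}
D_1&:=\sum_j\big(\Psi'(x_j)-\Psi'(j)\big)v_j^2+f\big(\Psi(x_0)-\varphi(0)\big)\\
&\qquad-\sum_I(q_I-q_I^0)(mc_m\nabla_Iu-\al e_I),\\
D_2&:=\sum_j\Psi'(j)v_j^2+\al\sum_Iq_I^0e_I .
\end{align*}
Suppose $\varphi$ is supported in $[-a,a]$ with $a\ge1$. Let $\Lambda:=\{|j|\le3aL\}\subset\Z_N$, and let $\I$ be the set of bonds with an endpoint in $\Lambda$. It has at most $CL$ bonds of each length. On $\mathcal A$ only $j\in\Lambda$ and $I\in\I$ contribute to these sums.

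By \eqref{moments} we have $\E\bar e_I\le Cm^{-\al-1}$. By Proposition \ref{couple}(a) and (c),
\be\label{cool}
\E\sum_{j\in\Lambda}|v_j^2-\bar v_j^2|+\E\sum_{I\in\I}|e_I-\bar e_I|=o(L).
\ee
In particular $\E\sum_\Lambda v_j^2+\E\sum_{\I}e_I\le CL$.

{\it Part 2c: the term $D_1$.} On $\mathcal A$,
\[
|\Psi(x_j)-\psi_j|\le C\delta,\qquad|\Psi'(x_j)-\Psi'(j)|\le\frac{C\delta}L,\qquad|q_I-q_I^0|\le\frac{C\delta}{L+m}.
\]
To see the last bound, note that $|u|\le C\delta(L+m)$ at both ends of any $I\in\I$. For $m\le L$, write $q_I$ and $q_I^0$ as averages of $\Psi'$. For $m>L$, use the first bound and $|d_I/m-1|\le C\delta$.

Let $a_I:=\one_{I\in\I}\,m/(L+m)$. By \eqref{omega}, $\sum c_ma_I^2\le C\sigma^{-2}$. So Proposition \ref{couple}(b) and \eqref{rigid} give
\[
\E\sum_Ic_ma_I|\nabla_Iu|\le C+C\sum_{m\ge1}m^{-1-\al/2}\le C .
\]
Altogether $\E[\one_{\mathcal A}|D_1|]\le C\delta$.

{\it Part 2d: the term $D_2$.} Its coefficients are $O(1/L)$. By \eqref{cool} we may replace $v$ and $e$ by $\bar v$ and $\bar e$, at a cost $o(1)$ in $L^1$. The kinetic sum then tends to zero in $L^2$, because $\int\varphi'=0$. The bonds with $m>m_0$ contribute at most $Cm_0^{-\al}$ in $L^1$. For fixed $m$, the sum of $q_I^0\bar e_I$ over $j$ has mean zero, since the $q_I^0$ sum to zero. Its variance is at most $C_m/L$ by \eqref{poincare} and \eqref{moments}. Hence $\E|D_2|\to0$ uniformly in $t$.

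{\it Part 2e: the endpoint terms.} For $j\in\Lambda$, the bounds \eqref{rigid}, \eqref{increment} and \eqref{apriori} give $\E|u_j|\le C\sigma^2$. On $\mathcal A$ we have $|\Psi(x_j)-\psi_j|^2\le C\delta|u_j|/L$. By Cauchy--Schwarz,
\[
\E\Big[\one_{\mathcal A}\Big|\sum_j\Psi(x_j)v_j-\ip\psi v\Big|\Big]\le C(\delta\sigma^2)^{1/2}L^{1/2}=C\sqrt\delta\,T .
\]
Also $\E|\ip\psi{v(0)}|\le C\sqrt L=o(T)$. Integrating \eqref{virial} in time now gives \eqref{goal}.
\end{proof}

{\bf Part 3: identification of the drift.} By \eqref{noneq} and \eqref{apriori}, every deterministic $\psi$ satisfies
\be\label{Lbound}
\E|\LL(\psi)|\le C_\la\big(\sigma|\psi|_*+\sigma^2|\nabla\psi|_\infty\big).
\ee
An integration by parts gives
\[
\LL(g)=\frac1T\int_0^\infty e^{-zt}\ip\theta{u(t)-u(0)}\,dt+\frac1\la\ip{Ag}{u(0)} .
\]
So \eqref{lin}, \eqref{smooth} and \eqref{apriori} show that $\LL(\sigma^{-2}g)-\widetilde y_L(\la)\to0$ in $L^1$.

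We approximate $\sigma^{-2}g$ by the test functions of Lemma \ref{balance}. With $\hat\varphi(\xi)=\int\varphi(x)e^{-i\xi x}dx$, let
\[
\mathcal Q(\varphi):=\frac1{2\pi}\int_\R(\la^2+|\xi|^{1+\al})|\hat\varphi|^2d\xi,\qquad\hat\varphi_*(\xi):=\frac1{\la^2+|\xi|^{1+\al}} .
\]
Then $\varphi_*(0)=\mathcal Q(\varphi_*)=G(\la)$. For $\psi_j=\varphi(j/L)$, Parseval's identity and \eqref{potter} give $\sigma^2|\psi|_*^2\to\mathcal Q(\varphi)$. Therefore
\[
\sigma^2|\psi-\sigma^{-2}g|_*^2\le\sigma^2|\psi|_*^2-2\ip\theta\psi+G_L(\la)\to\mathcal Q(\varphi-\varphi_*).
\]
Moreover $\sigma^2|\nabla(\psi-\sigma^{-2}g)|_\infty\to0$ by \eqref{g}. The norm $\mathcal Q^{1/2}$ is equivalent to the Sobolev norm of order $(1+\al)/2>1/2$. In that space $C_c^\infty$ is dense and evaluation at $0$ is continuous. Letting $\varphi\to\varphi_*$ in Lemma \ref{balance} and using \eqref{Lbound}, we obtain for every $\la>0$
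\[
\widetilde y_L(\la)\to\frac{fG(\la)}\la=\frac f\gamma\la^{-1-2H}\quad\text{in probability}.
\]
The right side is the Laplace transform of $y(\tau):=f\tau^{2H}/(\gamma\Gamma(1+2H))$.

Let $\eta$ be a continuous probability density supported near $\tau=1$. By the Weierstrass theorem, $e^\tau\eta(\tau)$ is a uniform limit of polynomials in $e^{-\tau}$. With \eqref{apriori}, this gives $\int\eta y_L\to\int\eta y$ in probability. Shrinking the support of $\eta$ and using \eqref{equi}, we conclude that $y_L(1)\to y(1)$ in probability. This is the assertion $x_0(T)/\chi(T)\to f$.
\end{proof}

\end{document}
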